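\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\proof}{\noindent{\it Proof.$\:\:$}}
\newcommand{\hB}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
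\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ree}{Re}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{kor}[prop]{Corollary}
\newtheorem{con}[prop]{Conjecture}

\title{Cohomology of lattices with coefficients in the distribution
globalization of a Harish-Chandra module}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Fix a connected semisimple Lie group $G$ whose center is finite. We write $\fg$
for its Lie algebra, $K$ for a maximal compact subgroup, and $X=G/K$ for the
symmetric space, with base point $o$. A Harish-Chandra module $V$ has a dual
$\tilde V$, a smooth globalization $V_\infty$, and a distribution globalization
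$V_{-\infty}=(\tilde V_\infty)'$.

For a lattice $\Gamma\subset G$, the standard cochain complex with its product
topology makes $H^p(\Gamma,V_{-\infty})$ a locally convex space. The part of
\cite[Conjecture 1.1]{BO95} that concerns non-cocompact groups is the following.

\begin{con}[Bunke--Olbrich]\label{con}
For every torsion-free lattice $\Gamma\subset G$ the spaces
$H^p(\Gamma,V_{-\infty})$ are Hausdorff and of finite dimension.
\end{con}

Bunke and Olbrich settled the case of real rank one
(\cite[Section 8]{BO95}, see also \cite{BO98}). The other assertions of their
conjecture concern cocompact lattices, which they treated in arbitrary rank in
\cite{BO97}. For arithmetic groups, Deitmar and Hilgert \cite{DH} computed
cuspidal cohomology with certain infinite-dimensional coefficients. The
comparison theorem for $\fn$-cohomology, which is the second theme of
\cite{BO95}, was recently proved for all parabolic subgroups of linear groups by
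Xiao and Yu \cite{XY}. As far as we know, Conjecture \ref{con} has remained open
for non-cocompact lattices in higher rank.

We prove the conjecture in full and express the cohomology in terms of
automorphic forms. Let $\cZ$ be the center of $\cU(\fg)$. Let
$\cA(\Gamma\backslash G)$ be the space of $K$-finite, $\cZ$-finite functions of
moderate growth on $\Gamma\backslash G$.

\begin{theorem}\label{main}
Let $\Gamma\subset G$ be any lattice, $V$ a Harish-Chandra module, and $p\ge0$.
\begin{enumerate}
\item $H^p(\Gamma,V_{-\infty})$ is finite-dimensional and Hausdorff. It is dual
to $H_p(\Gamma,\tilde V_\infty)$.
\item There is a natural isomorphism
$$H^p(\Gamma,V_{-\infty})\cong
\Ext^p_{(\fg,K)}(\tilde V,\cA(\Gamma\backslash G))\ .$$
\end{enumerate}
\end{theorem}

The rank is arbitrary. The group $G$ may be non-linear and may have compact
factors. The lattice may be reducible, non-arithmetic or non-congruence, and it
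may have torsion.

For finite-dimensional $V$ the second assertion reads
$H^*(\Gamma,V)\cong H^*(\fg,K;\cA(\Gamma\backslash G)\otimes V)$. This is
Borel's conjecture. Franke \cite{Fr} proved it for congruence subgroups of
algebraic groups by means of Langlands' spectral decomposition. We obtain it for
all lattices, by an argument which uses no Eisenstein series. We do not reprove
Franke's theorem that all automorphic forms come from Eisenstein series; see
\cite{He} for a direct approach to that statement for $SL(2,\Z)$.

Put $\|g\|=e^{\dist(o,go)}$. Consider the Fr\'echet space of functions on $G$ all
of whose left and right derivatives lie in $\|g\|^{-N}L^2(G)$ for every $N$. Let
$\cE$ be the space of right $K$-finite vectors in its dual. It is a
$(\fg,K)$-module under the right action and a $G$-module under the left action.
Theorem \ref{main} rests on three vanishing theorems.
\begin{itemize}
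\item $\Ext^p_{(\fg,K)}(\tilde V,\cE)=0$ for $p\ge1$ (Theorem \ref{ext}). This is
the moderate growth analog of the theorem of Kashiwara and Schmid \cite{KS} used
in \cite{BO97}. It yields resolutions of $V_{-\infty}$ in arbitrary rank.
\item The terms of these resolutions are $\Gamma$-acyclic (Theorem \ref{gam}).
\item Their $\Gamma$-invariants are acyclic for the functor of $\cZ$-finite
vectors (Theorem \ref{fin}). For congruence subgroups this is essentially
Franke's acyclicity theorem.
\end{itemize}

The first and the third are proved by changing a weight, one simple root at a
time (Section \ref{weights}). The weighted spaces, the functor $\Fin$, and the
comparison of weights by means of the constant term go back to Franke. A rank
one version of the comparison on $X$ is \cite[Lemma 2.3]{BO95}. The spectral
decomposition is replaced by the following argument. The Koszul complexes of
$\cZ$ form a holomorphic family of Fredholm complexes, parametrized by the
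infinitesimal character. Self-adjointness forces their cohomology in degree $i$
to be supported in codimension at least $i$. The acyclicity lemma of Peskine and
Szpiro \cite{PS} then gives the vanishing.

Theorem \ref{main} is deduced in Section \ref{coh}. In Section \ref{ex} we extend
the Euler characteristic formula for Fuchsian groups,
\cite[Proposition 9.1]{BO95}, to split groups of any rank.

\section{Change of weights}\label{weights}

In this section $G$ is a reductive group of Harish-Chandra's class. It will be
either a semisimple group as above or the factor $M$ of one of its parabolic
subgroups. The Killing form of the ambient group defines the metric on $X$ and
the Casimir operator $\Omega$. Let $\tau$ be a finite-dimensional unitary
representation of $K$.

We treat two situations at once. In both we have the following data.
\begin{itemize}
\item A manifold $Y$ with a right $G$-action and an invariant measure, an algebra
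$\cD$ of differential operators on $Y$, and a notion of {\em section}.
\item A Euclidean space $\fa\subset\fg$, and a set $\Delta$ of simple roots which
is a basis of $\fa^*$. The dual basis is denoted by $(\varpi_\alpha)$.
\item A smooth proper map $h:Y/K\to\fa$. Its $\cD$-derivatives of positive order
are bounded, and each $\alpha(h)$, $\alpha\in\Delta$, is bounded below.
\item For each $\alpha\in\Delta$ a finite set $\cP_\alpha$ of parabolic subgroups
$P=MAN$. After conjugation by $K$, which we suppress, they are standard with
$A=\exp\R\varpi_\alpha$. Each $M$ carries data of the same kind, with
$\fa_M=\varpi_\alpha^\perp$, simple roots $\Delta\setminus\{\alpha\}$, and the
restriction of $\tau$ to $K_M=K\cap M$.
\end{itemize}
On $Y_P:=Y_M\times\R$ we use the operators $\cD_P=\cD_M[\partial]$,
$\partial=d/ds$, and the functions
$$h_P(y,s)=h_M(y)+s\varpi_\alpha\ ,\qquad x=\alpha(h_P)\ .$$

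{\em The group case.} Here $G$ has compact center, and $K$ is a closed subgroup
of a compact Lie group $K_0$. Put $Y=K_0\times_KG$ and
$\cD=\cU(\fk_0)\otimes\cU(\fg)$, acting from the left and from the right. A
section is a function $f:Y\to V_\tau$ with $f(yk)=\tau(k)^{-1}f(y)$. The space
$\fa$ comes from an Iwasawa decomposition. The map $h$ is the Cartan projection
$k_0\exp(v)k\mapsto v\in\overline{\fa^+}$, smoothed by convolution with a
$K$-biinvariant test function of integral one. The set $\cP_\alpha$ consists of
one standard parabolic subgroup, and $Y_M=K_0\times_{K_M}M$.

By the Cartan decomposition, for large $T$ the map
$\iota(k,m,s)=km\exp(s\varpi_\alpha)$ identifies $\{x>T\}/K_M$ with an open
subset of $Y/K$. On this subset $h-h_P$ is bounded, and outside of it $\alpha(h)$
is bounded.

{\em The lattice case.} We start with a lattice $\Gamma$ in a connected
semisimple group with finite center and without compact factors, and with a
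finite-dimensional unitary representation $\varphi$ of $\Gamma$. Put
$Y=\Gamma\backslash G$ and $\cD=\cU(\fg)$. A section is a function
$f:G\to V_\varphi\otimes V_\tau$ with
$f(\gamma gk)=(\varphi(\gamma)\otimes\tau(k)^{-1})f(g)$. Let $\fa$ be the split
component of a minimal $\Gamma$-cuspidal parabolic subgroup. Let $\cP_\alpha$
represent the $\Gamma$-classes of maximal cuspidal parabolic subgroups of type
$\alpha$. On each Siegel set, $h$ is the logarithm of the $A$-coordinate up to a
bounded error. We use the following facts from reduction theory.
\begin{itemize}
\item[(R1)] $1+|h(g)|$ is comparable to $1+\dist(\Gamma o,go)$.
\item[(R2)] For $P\in\cP_\alpha$ we have $\Gamma\cap P\subset MN$, and
$\Gamma\cap N$ is cocompact in $N$. The image $\Gamma_M$ of $\Gamma\cap P$ is a
lattice in $M$, for which all the present statements hold again. We put
$Y_M=\Gamma_M\backslash M$ and let $\varphi_M$ be the action of $\Gamma_M$ on
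$V_\varphi^{\Gamma\cap N}$.
\item[(R3)] View $h_P$ and $x$ as functions of $nm\exp(s\varpi_\alpha)k\in G$.
For large $T$ the sets $\{x>T\}\subset(\Gamma\cap P)\backslash G$,
$P\in\cP_\alpha$, embed into $Y$ with disjoint images. On these $h-h_P$ is
bounded, and outside of them $\alpha(h)$ is bounded.
\item[(R4)] Each fiber $(\Gamma\cap N)\backslash Ng$ in $\{x>T\}$ can be written
with a $g$ such that $\|\Ad(g^{-1})|_\fn\|\le Ce^{-x}$.
\end{itemize}
For arithmetic groups see \cite{Bo} and \cite[Section 2]{Fr}, and for groups of
real rank one see \cite{GR}. These statements pass to products, finite coverings
and commensurable groups. By the arithmeticity theorem \cite{Ma} they therefore
hold in general; compare \cite[Chapter 2]{La} and \cite{OW}.

For $\mu\in\fa^*$ put $\mu_\alpha=\mu(\varpi_\alpha)$, so that
$\mu=\sum\mu_\alpha\alpha$. We write $\mu\le\mu'$ if $\mu_\alpha\le\mu'_\alpha$
for all $\alpha$. We call $\mu$ {\em dominant} if $\langle\mu,\alpha\rangle>0$ for
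all $\alpha\in\Delta$. This implies that all $\mu_\alpha$ are positive.

Let $S_\mu$ be the Fr\'echet space of smooth sections for which the seminorms
$\|e^{\mu(h)}Du\|_{L^2}$, $D\in\cD$, are finite. Cut-off functions of $h/j$,
$j\to\infty$, show that sections of compact support are dense in it. Its
conjugate dual $\cC_\mu$ is thus a space of distribution sections. It is a
$\cZ$-module and increases with $\mu$. We put $\cC_\infty=\bigcup_\mu\cC_\mu$.
The corresponding spaces on $Y_M$ are $S^M_\mu$ and $\cC_\mu^M$; they depend only
on $\mu|_{\fa_M}$. Those on $Y_P$ are denoted by $S_\mu^P$ and $\cB^P_\mu$. A
function is called {\em tame} if it is bounded together with all its
$\cD$-derivatives. Multiplication by $K$-invariant tame functions preserves
$\cC_\mu$, and $e^{\nu(h)}\cC_\mu=\cC_{\mu+\nu}$.

Choose a Cartan subalgebra $\fh\supset\fa$ which is stable under the Cartan
involution $\theta$. A character $\chi$ of $\cZ$ corresponds to a Weyl group orbit
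in $\fh_\C^*$, whose elements we call the {\em parameters} of $\chi$. The weight
$\mu$ is {\em $\chi$-regular} if $\mu_\alpha\ne\Ree\Lambda(\varpi_\alpha)$ for all
$\alpha\in\Delta$ and all parameters $\Lambda$. With $I_\chi=\ker\chi$ we put, for
a $\cZ$-module $\cC$,
$$\Ext^i_\chi(\cC)=\Ext^i_\cZ(\cZ/I_\chi,\cC)\ ,\qquad
\Fin^i_\chi(\cC)=\varinjlim_k\Ext^i_\cZ(\cZ/I_\chi^k,\cC)\ .$$
The second functor is local cohomology \cite{Ha}. Both functors commute with
direct limits and vanish for $i>\dim\fh$. They vanish in all degrees if some
element of $I_\chi$ is bijective on $\cC$.

Iterating the passage from $G$ to $M$ gives finitely many groups with data, $G$
itself included. We call them the {\em Levi factors}, and we put
$\fh_M=\fh\cap\fm$.

\begin{theorem}\label{desc}
Let $\Phi$ be $\Ext$ or $\Fin$. Assume that $\Phi^i_\chi(\cC_\mu)\ne0$, where
either $\mu$ is dominant and $\chi$-regular, or $\mu=\infty$. Then there are a
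Levi factor $M$ and a parameter $\Lambda$ of $\chi$ such that
$$\Phi^i_{\chi_M}(\cC^M_\nu)\ne0$$
for some $\nu$ in each neighborhood of $0\in\fa_M^*$. Here $\chi_M$ is the
character of $\cZ(\fm)$ with parameter $\Lambda|_{\fh_M}$.
\end{theorem}

The proof needs three lemmas. In them we fix $\alpha\in\Delta$, an arbitrary
$\mu\in\fa^*$, and $\mu'=\mu+t\alpha$ with $0<t\le1$. For $P\in\cP_\alpha$ put
$$\cB^P=(\cB^P_\mu+\cB^P_{\mu'})/\cB^P_\mu\ .$$
This is a module over $\cZ_P=\cZ(\fm)[\partial]$. The normalized Harish-Chandra
homomorphism $\gamma_P:\cZ\to\cZ_P$ makes $\cZ_P$ a free $\cZ$-module of finite
rank.

\begin{lem}\label{quot}
There is an isomorphism of $\cZ$-modules
$\cC_{\mu'}/\cC_\mu\cong\bigoplus_{P\in\cP_\alpha}\cB^P$.
\end{lem}
\proof
An element of $\cC_{\mu'}$ lies in $\cC_\mu$ if $\alpha(h)$ is bounded above on its
support. The same is true on $Y_P$. Mark by $+$ the submodules of sections
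supported in $\{x\ge T+1\}$. Cutting off, we obtain
$$\cC_{\mu'}/\cC_\mu=\cC^+_{\mu'}/\cC^+_\mu\ ,\qquad
\cB^P=\cB^{P,+}_{\mu'}/\cB^{P,+}_\mu\ .$$
The comparisons of derivatives below show that cut-off functions of $x$ are tame
on both sides. So we need only consider test sections supported in $\{x>T\}$. We
write $l=m\exp(s\varpi_\alpha)$, $\fl=\fm\oplus\R\varpi_\alpha$, and
$\rho_P=\frac12\tr\ad(\varpi_\alpha)|_\fn$.

Consider the lattice case. By (R3) we may work on one quotient
$(\Gamma\cap P)\backslash G$ and replace $h$ by $h_P$. Let $\Pi$ be the orthogonal
projection onto the left $N$-invariant sections. It commutes with right
derivatives and with functions of $h_P$. Apply the Poincar\'e inequality for the
flat unitary bundle defined by $\varphi$ on the compact manifold
$(\Gamma\cap N)\backslash N$. For a basis $(U_j)$ of $\fn$ it gives
$$\int|(u-\Pi u)(ng)|^2\,dn\le
C\sum_j\int|(R_{\Ad(g^{-1})U_j}u)(ng)|^2\,dn\ .$$
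The same holds with $Du$ in place of $u$. By (R4), $1-\Pi$ is continuous from the
seminorms of $S_\nu$ to those of $S_{\nu+\alpha}$, for every $\nu$. Dually,
$(1-\Pi)\cC^+_{\mu'}\subset\cC^+_{\mu'-\alpha}\subset\cC_\mu^+$. Hence
$\cC^+_{\mu'}/\cC^+_\mu=\Pi\cC^+_{\mu'}/\Pi\cC^+_\mu$.

The map $u\mapsto e^{-s\rho_P}u(l)$ is, up to a constant, unitary from
$N$-invariant sections to sections on $Y_P$. Since
$\cU(\fg)=\fn\cU(\fg)+\cU(\fl)\cU(\fk)$, it makes the two families of seminorms
equivalent. It transforms $z\in\cZ$ into $\gamma_P(z)$. This settles the lattice
case.

In the group case put $\bar\fn=\theta\fn$ and
$b(l)=\Ad(\theta(l)^{-1}l)|_{\bar\fn}$. On $\{x>T\}$ the matrices
$\Ad(l)|_{\bar\fn}$ and $b(l)$ are $O(e^{-x})$, together with all their
derivatives. For $U\in\bar\fn$ and $U'=(1-b(l))^{-1}U$ we have
$$U=\Ad(l^{-1})(1+\theta)\Ad(l)U'-(1+\theta)b(l)U'\ .$$
So at the point $kl$, the right derivative along $U$ is a combination of left
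$\fk_0$-derivatives and right $\fk$-derivatives. Its coefficients are $e^{-x}$
times tame functions. For $U\in\fk$ and a section $u$ we have
$R_UR_Du=R_{[U,D]}u-\tau(U)R_Du$. Since $\fg=\bar\fn+\fl+\fk$, induction on the
degree of $D\in\cU(\fg)$ gives
$$(R_Du)\circ\iota=\tilde D(u\circ\iota)\ ,$$
where $\tilde D$ is a combination of elements of $\cD_P$ with tame matrix
coefficients. If $D\in\bar\fn\cU(\fg)$, then even $e^x\tilde D$ is of this form.
Conversely, $\cD_P\subset\cD$.

The measure of $Y$ corresponds to a constant multiple of
$e^{2s\rho_P}\det(1-b(l))$ times that of $Y_P$. The determinant and its inverse
are tame. Therefore $f\mapsto e^{s\rho_P}f\circ\iota$ identifies $\cC_\nu^+$ with
$\cB_\nu^{P,+}$ for all $\nu$. Since $\cZ\subset\cZ(\fl)+\bar\fn\cU(\fg)$, it
transforms $z\in\cZ$ into $\gamma_P(z)+e^{-x}D'$, where $D'$ has tame
coefficients. The last term maps $\cB^{P,+}_{\mu'}$ into
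$\cB^{P,+}_{\mu'-\alpha}\subset\cB^{P,+}_\mu$, so it vanishes on the quotient.
\hB

\begin{lem}\label{ode}
Let $\lambda\in\C$ with $\Ree\lambda\ne\mu_\alpha,\mu'_\alpha$. Then
$\partial-\lambda$ is surjective on $\cB^P$. It is injective unless
$\Ree\lambda=\nu_\alpha$ for a point $\nu$ of the open segment $(\mu,\mu')$. In
that case its kernel is isomorphic to $\cC^M_\nu$ as a $\cZ(\fm)$-module.
\end{lem}
\proof
Replacing $u(y,s)$ by $u(y,s+r)$ multiplies each seminorm of $S^P_\mu$ by
$e^{-r\mu_\alpha}$. Hence the adjoint $-\partial-\bar\lambda$ is invertible on
$S_\mu^P$. Its inverse sends $u$ to
$$\int_0^\infty e^{\bar\lambda r}u(y,s+r)\,dr\quad\mbox{or}\quad
-\int_{-\infty}^0e^{\bar\lambda r}u(y,s+r)\,dr\ ,$$
according as $\Ree\lambda<\mu_\alpha$ or $\Ree\lambda>\mu_\alpha$. The same applies
to $\mu'$. So $\partial-\lambda$ is bijective on $\cB_\mu^P$ and on $\cB_{\mu'}^P$.
It follows that it is surjective on $\cB^P$, with the same kernel as on the sum
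$\cB_\mu^P+\cB_{\mu'}^P$. This sum is the conjugate dual of
$S_\mu^P\cap S_{\mu'}^P$.

If $\Ree\lambda\notin[\mu_\alpha,\mu'_\alpha]$, then both inverses are given by the
same integral. They preserve the intersection, and the kernel is zero.

Now let $\Ree\lambda=\nu_\alpha$. The distributions annihilated by
$\partial-\lambda$ have the form $e^{\lambda s}f(y)$. Their value on $u$ is the
value of $f$ on $Ju=\int e^{\bar\lambda s}u(\cdot,s)\,ds$. For some $\epsilon>0$ we
have
$$|e^{\lambda s}|\,e^{\nu(h_M)}=e^{\nu(h_P)}\le
e^{-\epsilon|x|}\max(e^{\mu(h_P)},e^{\mu'(h_P)})\ .$$
By the Cauchy--Schwarz inequality, $J:S_\mu^P\cap S_{\mu'}^P\to S_\nu^M$ is
continuous. It has the continuous right inverse
$v\mapsto e^{-\bar\lambda s}\eta(x)v$, where $\eta\in C_c^\infty(\R)$ and
$\int\eta=1$. Thus $e^{\lambda s}f$ lies in $\cB_\mu^P+\cB_{\mu'}^P$ if and only if
$f\in\cC^M_\nu$.
\hB

\begin{lem}\label{wall}
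Let $\mu,\mu'$ be $\chi$-regular, and assume
$\Phi^i_\chi(\cC_{\mu'}/\cC_\mu)\ne0$. Then there are $P\in\cP_\alpha$, a parameter
$\Lambda$ of $\chi$, and $\nu\in(\mu,\mu')$ such that
$$\nu_\alpha=\Ree\Lambda(\varpi_\alpha)\ ,\qquad
\Phi^i_{\chi_M}(\cC_\nu^M)\ne0\ .$$
The weight $\nu|_{\fa_M}$ is $\chi_M$-regular.
\end{lem}
\proof
By Lemma \ref{quot} we have $\Phi^i_\chi(\cB^P)\ne0$ for some $P$. The characters
of $\cZ_P$ lying over $\chi$ are the pairs $(\chi_M,\lambda)$ given by
$\Lambda|_{\fh_M}$ and $\lambda=\Lambda(\varpi_\alpha)$, where $\Lambda$ is a
parameter of $\chi$. Since $\cZ_P$ is finite and free over $\cZ$,
$$\Ext^i_\chi(\cB^P)=\Ext^i_{\cZ_P}(\cZ_P/I_\chi\cZ_P,\cB^P)\ ,\qquad
\Fin^i_\chi(\cB^P)=\bigoplus\Fin^i_{(\chi_M,\lambda)}(\cB^P)\ .$$
So $\Phi^i_{(\chi_M,\lambda)}(\cB^P)\ne0$ for one of these characters. As
$\partial-\lambda$ is surjective,
\begin{align*}
\Ext^i_{(\chi_M,\lambda)}(\cB^P)&=\Ext^i_{\chi_M}(\ker(\partial-\lambda))\ ,\\
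\Fin^i_{(\chi_M,\lambda)}(\cB^P)&=
\varinjlim_k\Fin^i_{\chi_M}(\ker(\partial-\lambda)^k)\ ,
\end{align*}
and $\ker(\partial-\lambda)^k$ is an iterated extension of copies of
$\ker(\partial-\lambda)$. The first assertion now follows from Lemma \ref{ode}.

The basis of $\fa_M$ dual to $\Delta\setminus\{\alpha\}$ consists of vectors
$\varpi_\beta-c_\beta\varpi_\alpha$. For $w$ in the Weyl group of $\fm_\C$, the form
$\nu-\Ree w\Lambda$ vanishes on $\varpi_\alpha$. Its value on such a vector is
therefore $\mu_\beta-\Ree w\Lambda(\varpi_\beta)\ne0$.
\hB

\noindent{\it Proof of Theorem \ref{desc}.}
Dominant $\chi$-regular weights are cofinal, so we may assume $\mu\ne\infty$. We
use induction on $|\Delta|$. If $\Delta=\emptyset$, or if
$\Phi^i_\chi(\cC_{\epsilon\mu})\ne0$ for arbitrarily small $\epsilon>0$, take $M=G$.

Otherwise, note that $s\mu$ is $\chi$-regular for all but finitely many $s$. Choose
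$0<s_0<\dots<s_N=1$ such that all $s_j\mu$ are $\chi$-regular and
$\Phi^i_\chi(\cC_{s_0\mu})=0$. Go from $s_j\mu$ to $s_{j+1}\mu$ by increasing one
coordinate after the other. The corners of this staircase are $\chi$-regular. If
the subdivision is fine enough, then the staircase consists of dominant weights
and all its steps have $t\le1$.

By the long exact sequences, Lemma \ref{wall} applies to one of the steps. The
resulting weight $\nu|_{\fa_M}$ is dominant and $\chi_M$-regular. Now apply the
induction hypothesis to $M$.
\hB

Small weights are controlled by Hilbert space arguments. For an integer $s\ge0$
let $\cH^s_\mu$ be the Hilbert space of sections with $e^{-\mu(h)}R_Df\in L^2$ for
all $D\in\cU(\fg)$ of degree at most $2s$. Let $\cH_\mu^{-s}$ be the conjugate dual
of $\cH^s_{-\mu}$. In the lattice case $\cC_\mu=\bigcup_s\cH^s_\mu$. We call $\chi$
{\em Hermitian} if it is real on the formally self-adjoint elements of $\cZ$.

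\begin{lem}\label{base}
\begin{enumerate}
\item Let $\mu$ range over a bounded set. If $\Ree c$ is sufficiently large, then
$\Omega-c:\cH^{s+1}_\mu\to\cH^s_\mu$ is an isomorphism for all $s\in\Z$, and
$\Omega-c$ is bijective on $\cC_\mu$.
\item In the lattice case, assume that $\chi$ is not Hermitian. Then some
$z\in I_\chi$ is bijective on $\cC_\mu$ for all sufficiently small $\mu$.
\end{enumerate}
\end{lem}
\proof
Let $z\in\cZ$ be elliptic of order $2m$ on $X$. Translate the interior elliptic
estimate on a ball and integrate it over $Y$. This shows that $f\in\cH^0_\mu$ and
$zf\in\cH^s_\mu$, $s\ge0$, imply $f\in\cH_\mu^{s+m}$. In particular, if $z$ is
formally self-adjoint, then it is self-adjoint with domain $\cH^m_0$.

The operator $\Omega$ is bounded above, and $e^{-\mu(h)}\Omega e^{\mu(h)}-\Omega$
has order one and bounded coefficients. Its product with $(\Omega-c)^{-1}$ tends
to zero in norm as $\Ree c\to\infty$. This gives the isomorphism for $s=0$. For
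$s>0$ it follows by regularity, and for $s<0$ by duality. Hence $\Omega-\bar c$ is
invertible on $S_\mu$; in the group case we use here that it commutes with $K_0$.
This proves 1.

For 2, choose a formally self-adjoint $z_0$ with $\chi(z_0)\notin\R$. We can take
it elliptic, of order $2m$ say: either $z_0=\Omega$ will do, or we may add a high
power of $\Omega$. Then $z=z_0-\chi(z_0)$ is an isomorphism $\cH_0^m\to\cH_0^0$. So
is $e^{-\mu(h)}ze^{\mu(h)}$ for small $\mu$, since it depends continuously on $\mu$
in the operator norm. As $z$ commutes with $\Omega$, assertion 1 shows that
$z:\cH_\mu^{s+m}\to\cH^s_\mu$ is an isomorphism for all $s$.
\hB

\section{The standard resolution in arbitrary rank}\label{res}

We return to the group $G$ of the introduction. The Casselman--Wallach theorem
(\cite{Ca}, \cite[Chapter 11]{Wa}) will be used in the following form. For a
Harish-Chandra module $W$, matrix coefficients give an isomorphism
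\begin{equation}\label{cw}
(W_\infty)'\cong\Hom_{(\fg,K)}(W,\cE)\ ,
\end{equation}
and this functor of $W$ is exact.

The $(\fg,K)$-module $Q_\tau=\cU(\fg)\otimes_{\cU(\fk)}V_\tau$ is projective and
noetherian. By a theorem of Harish-Chandra its $K$-isotypic components are
finitely generated over $\cZ$ \cite[3.4]{Wa}. Put
$$\cE_\tau=\Hom_{(\fg,K)}(Q_\tau,\cE)=\Hom_K(V_\tau,\cE)\ .$$
This is the space $\cC_\infty$ of the group case, for $K_0=K$ and the dual of
$\tau$. Left derivatives are combinations of right derivatives with coefficients
of moderate growth. Therefore we also have $\cE_\tau=\bigcup_{s,\mu}\cH^s_\mu$.

\begin{theorem}\label{ext}
For every Harish-Chandra module $W$ we have
$$\Ext^p_{(\fg,K)}(W,\cE)=0\ ,\qquad p\ge1\ .$$
\end{theorem}

As is usual for comparison theorems, the proof uses the subrepresentation theorem
and dimension shifting. We first move the infinitesimal character far away.

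\begin{lem}\label{far}
Let $W$ be irreducible. Then there are $\tau$, $\chi$, a finite-dimensional
$G$-module $F$, and a surjection $(Q_\tau/I_\chi Q_\tau)\otimes F\to W$, such that
$\Fin^i_\chi(\cE_\tau)=0$ for all $i\ge1$.
\end{lem}
\proof
Let $M_0A_0N_0$ be the standard minimal parabolic subgroup. By Casselman's
subrepresentation theorem, $W$ embeds into a principal series module
$I(\sigma,\lambda)$ with $\sigma$ irreducible. It consists of the $K$-finite
functions with $f(nmag)=a^{\lambda+\rho}\sigma(m)f(g)$. Let $\Lambda_0$ be its usual
parameter, and let $\tau$ be a $K$-type of $W$.

Choose a unit vector $v\in\Lambda^{\dim\fn_0}\fn_0$ and put
$\psi(g)=|\Ad(g^{-1})v|^2$. Then $\psi(nmak)=a^{-4\rho}$. The right translates of
$\psi^j$ span a finite-dimensional module $F_j$. Multiplication is a homomorphism
$$W\otimes F_j\to I(\sigma,\lambda-4j\rho)$$
which is injective on $W\otimes\psi^j$. Let $\chi_j$ be the character with
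parameter $\Lambda_0-4j\rho$. The finite-dimensional $\cZ$-module
$\Hom_K(V_\tau,W\otimes F_j)$ has a non-zero quotient on which $\cZ$ acts by
$\chi_j$. Hence it contains a $\chi_j$-eigenvector. This vector defines a non-zero,
and thus surjective, map $(Q_\tau/I_{\chi_j}Q_\tau)\otimes\tilde F_j\to W$.

Suppose that $\Fin^i_{\chi_j}(\cE_\tau)\ne0$ for some $i\ge1$. Theorem \ref{desc}
provides a Levi factor $M$ and a parameter $w(\Lambda_0-4j\rho)$. We have
$M\ne M_0$. Indeed, $\cZ(\fm_0)$ acts on $\cC^{M_0}_0$ through a finite-dimensional
quotient, and such a module has no higher local cohomology.

The roots of $(\fg_\C,\fh_\C)$ orthogonal to $\rho\in\fa^*$ are exactly the roots of
$\fm_0$. Since $\fm$ has more roots than $\fm_0$, we get $w\rho|_{\fh_M}\ne0$. The
Killing form is positive definite on the real span of the roots, so
$$\Ree\chi_M(\Omega_M)=16j^2\,\bigl|w\rho|_{\fh_M}\bigr|^2+O(j)\to\infty\ .$$
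There are only finitely many pairs $(M,w)$, and $\tau$ does not depend on $j$.
Thus for large $j$, Lemma \ref{base} shows that $\Omega_M-\chi_M(\Omega_M)$ is
bijective on $\cC^M_\nu$ for all $|\nu|\le1$. This contradicts the conclusion of
Theorem \ref{desc}.
\hB

\noindent{\it Proof of Theorem \ref{ext}.}
Given $\tau$ and $\chi$, choose polynomial generators $z_1,\dots,z_n\in I_\chi$ of
$\cZ$. The Koszul chain complexes of $z_1^k,\dots,z_n^k$ on $Q_\tau$ form an inverse
system of complexes of projective modules. Their homology modules $H_{b,k}$ are
finitely generated and $\cZ$-finite, so they are Harish-Chandra modules.

Let $b\ge1$. We claim that $H_{b,k'}\to H_{b,k}$ vanishes for large $k'$. On each
$K$-isotypic component this is the usual statement for finitely generated modules
over a noetherian ring \cite[Lemma 2.5]{Ha}. The claim follows since $H_{b,k}$ has
finite length, so that the images stabilize.

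Apply $\Hom_{(\fg,K)}(\cdot,\cE)$ to the Koszul complexes and pass to the limit in
the hyper-Ext spectral sequences. Only the terms with $b=0$ remain. With
$Q_k=H_{0,k}=Q_\tau/(z_1^k,\dots,z_n^k)Q_\tau$ we obtain
\begin{equation}\label{lim}
\varinjlim_k\Ext^p_{(\fg,K)}(Q_k,\cE)=\Fin^p_\chi(\cE_\tau)\ .
\end{equation}

We now argue by induction on $p\ge1$. The functor $\Ext^p_{(\fg,K)}(\cdot,\cE)$
turns surjections of Harish-Chandra modules into injections. For $p=1$ this
follows from the exactness of (\ref{cw}), and for $p>1$ from the induction
hypothesis. It suffices to treat irreducible $W$. Take $\tau,\chi,F$ from Lemma
\ref{far}. Then $\Ext^p_{(\fg,K)}(W,\cE)$ injects into
$$\varinjlim_k\Ext^p_{(\fg,K)}(Q_k\otimes F,\cE)=
\varinjlim_k\Ext^p_{(\fg,K)}(Q_k,\cE\otimes\tilde F)\ .$$
The map $f(g)\mapsto g\cdot f(g)$ identifies the $(\fg,K)$-module
$\cE\otimes\tilde F$ with a sum of $\dim F$ copies of $\cE$. So the limit vanishes by
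(\ref{lim}).
\hB

Since $\cU(\fg)$ is noetherian, $\tilde V$ has a resolution
$\dots\to Q_{\tau_1}\to Q_{\tau_0}\to\tilde V\to0$ with all $\tau_j$
finite-dimensional. Theorem \ref{ext} and (\ref{cw}) give the following.

\begin{kor}\label{stand}
Every Harish-Chandra module $V$ admits an exact sequence of $G$-modules
$$0\to V_{-\infty}\to\cE_{\tau_0}\to\cE_{\tau_1}\to\cE_{\tau_2}\to\dots$$
in which the maps $\cE_{\tau_j}\to\cE_{\tau_{j+1}}$ are invariant differential
operators on $X$.
\end{kor}

\section{$\cE_\tau$ is $\Gamma$-acyclic}\label{acyc}

Let $\Gamma\subset G$ be any lattice. The rank one counterpart of the next theorem
is \cite[Theorem 6.1]{BO95}.

\begin{theorem}\label{gam}
$H^p(\Gamma,\cE_\tau)=0$ for all $p\ge1$.
\end{theorem}

We will replace a given cocycle by one of polynomial growth, for which a primitive
can be written down. The replacement comes from the following map.

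\begin{lem}\label{retr}
There is a smooth $\Gamma$-equivariant map $r:X\to X$ whose image is relatively
compact modulo $\Gamma$, and which satisfies
$$\dist(o,r(y))\le C(1+\dist(o,y))\ ,\qquad |dr_y|\le Ce^{C\dist(o,y)}\ .$$
\end{lem}
\proof
We may divide $G$ by its compact factors and use the data of the lattice case. Let
$\kappa:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,T+1]$ and to $1$ on
$[T+2,\infty)$. For $\alpha\in\Delta$ and $P\in\cP_\alpha$ define $r_\alpha$ on
$\{x>T\}\subset X$ by
$$nm\exp(s\varpi_\alpha)o\mapsto
nm\exp\bigl((s-\kappa(x)(x-T-1))\varpi_\alpha\bigr)o\ .$$
This map commutes with $\Gamma\cap P$. By (R3) it extends to a smooth
$\Gamma$-equivariant map of $X$ which is the identity outside the translates of
these sets.

The map $r_\alpha$ makes $\alpha(h)$ bounded, and it changes $\beta(h)$,
$\beta\ne\alpha$, only by a bounded amount. It moves $y$ by at most $C(1+|h(y)|)$.
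A shift of $s$ by $t$ distorts the metric by a factor of at most $e^{C|t|}$, and
$dx$ is bounded. By (R1), $r_\alpha$ satisfies both estimates. Let $r$ be the
composition of all the $r_\alpha$. Then $h\circ r$ is bounded, and the lemma follows
because $h$ is proper.
\hB

\noindent{\it Proof of Theorem \ref{gam}.}
Choose $u\in C_c^\infty(X)$ with $\sum_\gamma u(\gamma^{-1}y)=1$ on $r(X)$. Put
$u_\gamma(y)=u(\gamma^{-1}r(y))$. Let $[\gamma_0,\dots,\gamma_p]$ be the geodesic
simplex with vertices $\gamma_io$, defined by iterated coning. Using Whitney forms,
we define an endomorphism of the homogeneous bar resolution $\C[\Gamma^{p+1}]$ by
$$\Theta(\gamma_0,\dots,\gamma_p)=\sum_{\delta_0,\dots,\delta_p\in\Gamma}
\Bigl(\int_{[\gamma_0,\dots,\gamma_p]}
u_{\delta_0}\,du_{\delta_1}\wedge\dots\wedge du_{\delta_p}\Bigr)
(\delta_0,\dots,\delta_p)\ .$$
It is equivariant and preserves the augmentation. It is a chain map by Stokes'
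theorem and the identity $\sum u_\delta=1$. Hence it is equivariantly homotopic to
the identity.

For the tuples that occur, all $\dist(\delta_io,\delta_jo)$ are bounded by a
constant $R_0$. In each degree they therefore lie in finitely many $\Gamma$-orbits.
By convexity of the distance function, the simplex lies in the ball of radius
$\max_i\dist(o,\gamma_io)$ around $o$. For the same reason the partial derivatives
of its parametrization by a cube are bounded by its diameter. Lemma \ref{retr} now
shows that $\|\delta_0\|$, and the sum of the absolute values of the coefficients,
are at most $C\prod\|\gamma_i\|^C$.

Let $f:\Gamma^{p+1}\to\cE_\tau$ be a homogeneous cocycle. Its values on those
finitely many orbits lie in a single space $\cH_\mu^{-s}$, $s\ge0$. By Lemma
\ref{base} we can write $f\circ\Theta=(\Omega-c)^sf'$, where $f'$ is a homogeneous
cocycle with values in $\cH^0_\mu$. Left translation by $\gamma$ has norm at most
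$C\|\gamma\|^C$ on this space. Therefore
$$\|f'(\gamma_0,\dots,\gamma_p)\|_{\cH_\mu^0}\le C\prod\|\gamma_i\|^C\ .$$

Let $\psi_\gamma(g)=1/m$ if $\gamma$ is one of exactly $m$ elements of $\Gamma$
minimizing $\dist(\gamma o,go)$, and let $\psi_\gamma(g)=0$ otherwise. This is an
equivariant measurable partition of unity. Where $\psi_\gamma(g)\ne0$ we have
$\|\gamma\|\le\|g\|^2$. Moreover $\sum\|\gamma\|^{-N}<\infty$ for large $N$. Hence
$$b(\gamma_1,\dots,\gamma_p)=
\sum_\gamma\psi_\gamma\,f'(\gamma,\gamma_1,\dots,\gamma_p)$$
converges in $\cH^0_{\mu'}$ for large $\mu'$. The cocycle identity shows that $f'$ is
the coboundary of $b$. So $f\circ\Theta$ is the coboundary of $(\Omega-c)^sb$, and
the class of $f$ vanishes.
\hB

\section{${}^\Gamma\cE_\tau$ is $\Fin_\chi$-acyclic}

\begin{theorem}\label{fin}
Let $\Gamma\subset G$ be any lattice and $\chi$ a character of $\cZ$. Then the spaces
$\Ext^i_\chi({}^\Gamma\cE_\tau)$ are finite-dimensional, and
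$$\Fin^i_\chi({}^\Gamma\cE_\tau)=0\ ,\qquad i\ge1\ .$$
\end{theorem}

We begin by removing the compact factors. After passing to a finite covering we
have $G=G'\times G_c$, where $G_c$ is compact and $G'$ has no compact factors. We may
assume that $\tilde\tau=\tau'\otimes\tau_c$ is irreducible. The projection $\Gamma'$
of $\Gamma$ is a lattice in $G'$. It acts unitarily on the
$\Gamma\cap G_c$-invariants of $\tau_c$; call this representation $\varphi$.
Restriction to $G'$ turns the elements of ${}^\Gamma\cE_\tau$ into distribution
sections for $(G',\Gamma',\varphi,\tau')$. The algebra $\cZ(\fg_c)$ acts on them by a
character. So it suffices to prove the theorem with $\cZ(\fg')$ in place of $\cZ$.
From now on we omit the primes.

The module in question is then the space $\cC_\infty$ of the lattice case. Indeed, by
Lemma \ref{base} both consist of the distributions $(\Omega-c)^sf$, where $f$ is a
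section that is square integrable against an exponential weight, on $G$ and on
$\Gamma\backslash G$ respectively. These two conditions on $f$ are equivalent. This
follows from (R1) and the estimate
$$e^{-N\dist(\Gamma o,go)}\le\sum_{\gamma\in\Gamma}\|\gamma g\|^{-N}\le
Ce^{-(N-N_0)\dist(\Gamma o,go)}\ ,\qquad N\ge N_0\ ,$$
which holds for some $N_0$ because $\Gamma o$ is uniformly discrete.

Choose polynomial generators $z_1=\Omega,z_2,\dots,z_n$ of $\cZ$, where $n=\dim\fh$.
They identify the set of characters with $\C^n$.

\begin{lem}\label{model}
Each character $\chi_0$ has a neighborhood $U$ with the following property. There is
a complex $E^0\to\dots\to E^n$ of finite-dimensional vector spaces whose differential
$e_\chi$ depends holomorphically on $\chi\in U$, and there are natural isomorphisms
$$\Ext^i_\cZ(\cN,\cC_\infty)\cong H^i(E\otimes\cN^*)$$
for all finite-dimensional $\cZ$-modules $\cN$ supported in $U$. Here the entries of
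$e$ act on $\cN^*$ by holomorphic functional calculus.
\end{lem}
\proof
Let $U$ be bounded. Choose $\mu$ with $\mu_\alpha>\Ree\Lambda(\varpi_\alpha)$ for all
$\alpha$ and all parameters $\Lambda$ of points of $U$. By Lemma \ref{wall},
$\Ext^*_\chi(\cC_{\mu'}/\cC_\mu)=0$ for $\chi\in U$ and $\mu'\ge\mu$. So
$\Ext^*_\cZ(\cN,\cdot)$ takes the same value on $\cC_\mu$, $\cC_{\mu'}$ and
$\cC_\infty$.

Let $z_j$ have degree at most $2m_j$, with $m_1=1$. For $J\subset\{1,\dots,n\}$ put
$m_J=\sum_{j\in J}m_j$, and let $\xi_J$ be the corresponding basis vector of
$\Lambda^*\C^n$. Consider the graded Hilbert space
$$\cK^s_\mu=\bigoplus_J\cH_\mu^{s-m_J}\,\xi_J\ .$$
On $\cK^s_\mu\otimes\cN^*$ we have the bounded differential
$d=\sum_j(z_j\otimes1-1\otimes z_j)\,\xi_j\wedge$. The union over $s$ is the Koszul
complex which computes $\Ext^*_\cZ(\cN,\cC_\mu)$.

Let $q$ be contraction with $\xi_1$ followed by $(\Omega-c)^{-1}$, with $c$ as in Lemma
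\ref{base}. It preserves each $\cK^s_\mu$, and
$$dq+qd=1-(\Omega-c)^{-1}\otimes(\Omega-c)\ .$$
Thus $(\cK_\mu^s/\cK_\mu^{s+1})\otimes\cN^*$ is contractible. It follows that each
$\cK^s_\mu\otimes\cN^*$ computes $\Ext_\cZ^*(\cN,\cC_\infty)$. The same holds for every
$\mu'\ge\mu$.

Write $d_\chi$ for the differential when $\cN=\cZ/I_\chi$. For
$\mu'=\mu+\sum_{\alpha\in\Delta}\alpha$ the inclusion $\cK^1_\mu\to\cK^0_{\mu'}$ is
compact, by Rellich's lemma and the properness of $h$. It is also a
quasi-isomorphism for $d_{\chi_0}$. We now use the argument of Cartan and Serre. The
map $(a,b)\mapsto a+d_{\chi_0}b$, where $a$ is a cocycle of $\cK^1_\mu$ and
$b\in\cK^0_{\mu'}$, is onto the cocycles of $\cK^0_{\mu'}$. Its compact perturbation
$(a,b)\mapsto d_{\chi_0}b$ therefore has range of finite codimension. Hence the
cohomology is finite-dimensional.

Consequently $d_{\chi_0}$ has closed range on $\cK=\cK^0_\mu$. There is a graded
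orthogonal decomposition $\cK=d_{\chi_0}L\oplus E\oplus L$, where $\dim E<\infty$ and
$d_{\chi_0}$ is injective on $L$. The map
$$L\oplus E\oplus L\to\cK\ ,\qquad(a,b,a')\mapsto d_\chi a+b+a'\ ,$$
is holomorphic in $\chi$ and invertible at $\chi_0$. After shrinking $U$ it has a
holomorphic inverse on $U$. So $L\oplus d_\chi L$ is an exact subcomplex, and the
quotient is $E$ with a holomorphic differential $e_\chi$. By functional calculus the
same decomposition holds for $\cK\otimes\cN^*$.
\hB

Lemma \ref{model} contains the finiteness assertion of the theorem. It also shows that
$$\Sigma_i=\{\chi\:|\:\Ext^i_\chi(\cC_\infty)\ne0\}$$
is a complex analytic subset of $\C^n$. Indeed, it is locally given by the condition
$\operatorname{rank}e_\chi^{i-1}+\operatorname{rank}e^i_\chi<\dim E^i$.

\begin{lem}\label{codim}
$\dim_\C\Sigma_i\le n-i$.
\end{lem}
\proof
Let $\chi\in\Sigma_i$, and take $M$ and $\Lambda$ from Theorem \ref{desc}. Then
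$i\le\dim\fh_M$, and $\chi_M$ is Hermitian by Lemma \ref{base}. The preimage of
$\Sigma_i$ in $\fh^*_\C$ is an analytic set of the same dimension as $\Sigma_i$. We have
just seen that it is covered by the finitely many closed sets
$$\{\Lambda\:|\:w\Lambda|_{\fh_M}\mbox{ is a parameter of a Hermitian character}\}\ ,
\qquad\dim\fh_M\ge i\ ,$$
where $w$ runs over the Weyl group. One of these sets contains a non-empty connected
open piece $S$ of the regular part of maximal dimension.

For formally self-adjoint $z\in\cZ(\fm)$, the value of $z$ at $w\Lambda|_{\fh_M}$ is a
real-valued holomorphic function of $\Lambda\in S$. So it is constant. Such elements
span $\cZ(\fm)$, and therefore $w\Lambda|_{\fh_M}$ takes only finitely many values on
$S$. We conclude that $\dim S\le n-\dim\fh_M\le n-i$.
\hB

\noindent{\it Proof of Theorem \ref{fin}.}
We use the following case of the acyclicity lemma \cite[Lemme 1.8]{PS}. Over a
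regular local ring of dimension $d$, let $0\to F_d\to\dots\to F_0$ be a complex of
finitely generated free modules. If its homology in positive degrees has finite
length, then this homology is zero.

Let $\cO$ be the ring of germs of holomorphic functions at $\chi_0$. Put
$F_i=\Hom_\C(E^i,\cO)$, with the transpose of $e$ as differential. We claim that
$H_i(F)=0$ for $i\ge1$.

Otherwise let $\fp$ be a minimal prime in the support of $\bigoplus_{i\ge1}H_i(F)$, and
let $d$ be its height. Its zero set is an irreducible germ of dimension $n-d$. By
Lemma \ref{codim} this germ is not contained in $\Sigma_i$ for $i>d$. The rank
condition then shows that $H_i(F\otimes k(\fp))=0$ for $i>d$, where $k(\fp)$ is the
residue field. Split off contractible summands from $F_\fp$ until the differential
vanishes modulo $\fp$. What remains is a complex of free $\cO_\fp$-modules in degrees
$0,\dots,d$. By the choice of $\fp$, its homology in positive degrees is non-zero and of
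finite length. This contradicts the acyclicity lemma and proves the claim.

The $\cO$-module $\cI=\varinjlim_k(\cZ/I_{\chi_0}^k)^*$ is the injective hull of $\C$. For
$i\ge1$, Lemma \ref{model} now gives
$$\Fin^i_{\chi_0}(\cC_\infty)=H^i(\Hom_\cO(F,\cI))=\Hom_\cO(H_i(F),\cI)=0\ .$$
\hB

\section{$\Gamma$-cohomology}\label{coh}

We now combine the three vanishing theorems.

\medskip
\noindent{\it Proof of Theorem \ref{main}.}
By Corollary \ref{stand} and Theorem \ref{gam},
\begin{equation}\label{shap}
H^p(\Gamma,V_{-\infty})=H^p({}^\Gamma\cE_{\tau_\bullet})=
\Ext^p_{(\fg,K)}(\tilde V,{}^\Gamma\cE)\ .
\end{equation}
After decomposing $\tilde V$ we may assume that $I_\chi^k\tilde V=0$ for some $\chi$ and
$k$. By elliptic regularity, $\cA(\Gamma\backslash G)$ is the space of $\cZ$-finite
vectors in ${}^\Gamma\cE$. Let $\cA_\chi=\Fin^0_\chi({}^\Gamma\cE)$ be its generalized
$\chi$-eigenspace.

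Let $z_1,\dots,z_n$ generate $I_\chi$. The \v Cech complex computes local cohomology.
Applying Theorem \ref{fin} to each $K$-type, we see that
$$0\to\cA_\chi\to{}^\Gamma\cE\to\bigoplus_j{}^\Gamma\cE[z_j^{-1}]\to\dots\to
{}^\Gamma\cE[(z_1\cdots z_n)^{-1}]\to0$$
is an exact sequence of $(\fg,K)$-modules. The actions of $\cZ$ on $\Ext_{(\fg,K)}$
through the two arguments agree. So $\Ext^*_{(\fg,K)}(\tilde V,\cdot)$ vanishes on every
module on which some $z_j$ is bijective. This applies to the localized terms and to
the other generalized eigenspaces in $\cA(\Gamma\backslash G)$. Therefore
$$\Ext^p_{(\fg,K)}(\tilde V,{}^\Gamma\cE)=\Ext^p_{(\fg,K)}(\tilde V,\cA_\chi)=
\Ext^p_{(\fg,K)}(\tilde V,\cA(\Gamma\backslash G))\ .$$
This proves the second assertion.

Each element of $\Hom_K(V_{\tau_p},\cA_\chi)$ is annihilated by a power of $I_\chi$. The
socle of this $\cZ$-module is the finite-dimensional space
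$\Ext^0_\chi({}^\Gamma\cE_{\tau_p})$. Hence the module is artinian. The space
$H^p(\Gamma,V_{-\infty})$ is a subquotient of it which is annihilated by $I_\chi^k$. It is
thus finite-dimensional.

It remains to discuss the topology. The trivial module $\C$ has a resolution
$P_\bullet$ by finitely generated free $\C\Gamma$-modules. This is well known, and it
also follows from Section \ref{acyc}. Namely, $\Theta$ factors through the subcomplex
spanned by the tuples of diameter at most $R_0$, which is of finite type. So
$H^*(\Gamma,\cdot)$ commutes with direct limits, and \cite[VIII.4]{Br} applies.

Homotopy equivalences between $P_\bullet$ and the bar resolution induce continuous
maps of cochains. We can therefore compute the topology from
$\Hom_\Gamma(P_\bullet,V_{-\infty})$. This is the dual of the complex
$P_\bullet\otimes_\Gamma\tilde V_\infty$ of nuclear Fr\'echet spaces. The open mapping
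theorem holds for duals of such spaces and for their closed subspaces. Since the
cohomology is finite-dimensional, the coboundaries are closed. By the closed range
theorem, the boundaries in $P_\bullet\otimes_\Gamma\tilde V_\infty$ are closed as well.
Hence $H^p(\Gamma,V_{-\infty})$ is Hausdorff and dual to $H_p(\Gamma,\tilde V_\infty)$.
\hB

\section{Spherical principal series of split groups}\label{ex}

Let $G$ be split of rank $n$, and let $\Gamma$ be a lattice with $|\Delta|=n$. Any
subgroup of finite index in $SL(n+1,\Z)$ is an example. Let $r$ be the number of
$\Gamma$-classes of minimal cuspidal parabolic subgroups. Let $V$ be a spherical
principal series module whose Poisson transform is injective. This means that
$\tilde V$ is generated by its $K$-fixed vector. We denote the infinitesimal character
of $\tilde V$ by $\chi$.

\begin{prop}
The space $H^p(\Gamma,V_{-\infty})$ vanishes for $p>n$. For $p\le n$ it vanishes unless
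$\chi$ lies in the analytic set $\Sigma_p$, which has codimension at least $p$. For all
such $V$,
$$\sum_{p=0}^n(-1)^p\dim H^p(\Gamma,V_{-\infty})=r\ .$$
\end{prop}
\proof
Let $\tau$ and $\varphi$ be trivial. As $G$ is split, $\cZ$ is the algebra of invariant
differential operators on $X$. By Kostant and Rallis \cite{KR}, $Q_\tau$ is free over
$\cZ$, and $Q_\tau/I_\chi Q_\tau$ has the same $K$-multiplicities as $\tilde V$. Hence
$\tilde V=Q_\tau/I_\chi Q_\tau$, and the Koszul complex resolves it. By (\ref{shap}),
$H^p(\Gamma,V_{-\infty})=\Ext^p_\chi(\cC_\infty)$. Lemma \ref{codim} gives the vanishing
statements.

By Lemma \ref{model}, the Euler characteristic of $\Ext^*_\chi(\cC_\infty)$ does not
depend on $\chi\in\C^n$. We compute it for a generic parameter $\Lambda$. Namely, let
$\Ree\Lambda$ be dominant, and let no $w\Lambda|_{\fh_M}$ with $\fh_M\ne0$ define a
Hermitian character. Let $\mu$ be dominant and $\chi$-regular. Theorem \ref{desc} and
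Lemma \ref{base} show that $\Ext^i_\chi(\cC_\mu)=0$ for $i\ge1$. We prove by induction on
the rank, for all Levi factors, that $\dim\Ext^0_\chi(\cC_\mu)$ equals $r$ if
$\Ree\Lambda\le\mu$, and equals $0$ otherwise.

For $n=0$ the dimension is $1=r$. For $n>0$ and small $\mu$ it is $0$ by Lemma
\ref{base}. Now follow a staircase as in the proof of Theorem \ref{desc}, and consider a
step in the direction $\alpha$. Since $\Lambda$ is regular, $\cZ_P/I_\chi\cZ_P$ is
semisimple. By Lemmas \ref{quot} and \ref{ode}, the dimension increases by
$\sum\dim\Ext^0_{\chi_M}(\cC^M_\nu)$. The sum runs over $P\in\cP_\alpha$ and over the
parameters $\Lambda'$ of $\chi$ such that $\Ree\Lambda'|_{\fa_M}$ is dominant and
$\Ree\Lambda'(\varpi_\alpha)=\nu_\alpha$ for a point $\nu$ of the step.

By induction, a term is non-zero exactly if $\nu-\Ree\Lambda'$ is a non-negative
combination of $\Delta\setminus\{\alpha\}$. In that case
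$\langle\Ree\Lambda',\alpha\rangle\ge\langle\nu,\alpha\rangle>0$, and so
$\Lambda'=\Lambda$. The dimension therefore changes only at the step where
$\Ree\Lambda\le\mu$ begins to hold. There it increases by $\sum_{P\in\cP_\alpha}r_M$, where
$r_M$ is the number of classes of minimal cuspidal parabolic subgroups of $M$. This
sum equals $r$, because each minimal cuspidal parabolic subgroup lies in exactly one
maximal cuspidal parabolic subgroup of type $\alpha$.
\hB

\end{document}
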